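\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\title{Chasing Nested Convex Bodies Without Logarithmic Losses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In nested convex body chasing, a player is shown convex sets $K_1\supseteq K_2\supseteq\cdots$ in a $d$-dimensional normed space and must enter each one before seeing the next. Bubeck, Klartag, Lee, Li and Sellke determined the competitive ratio in $\ell^p_d$ up to logarithmic factors. Their upper bounds are $O(\sqrt{d\log d})$ for $p=2$ and $O(\sqrt d\log d)$ for $p=1$.

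We show that the optimal ratio is $\Theta(\max(\sqrt d,d^{1-1/p}))$ for every $1\le p\le\infty$, with constants independent of $p$, $d$ and the number of requests. In particular it is $\Theta(\sqrt d)$ in Euclidean space. For any norm admitting a $1$-strongly convex function of range $D$ on its unit ball, we improve their bound $O(\sqrt{dD\log d})$ to $O(\sqrt{dD})$. The algorithm follows a smoothed centroid of a Gibbs measure that has a different temperature at each length scale.
\end{abstract}

\section{Introduction}

Convex body chasing is an online problem posed by Friedman and Linial \cite{FL}. A player starts at a point $x_0$ of a normed space $(\R^d,\|\cdot\|)$. In round $t$ a nonempty closed convex set $K_t$ is revealed, and the player moves to some $x_t\in K_t$. After $T$ rounds the player has paid
\[\sum_{t=1}^{T}\|x_t-x_{t-1}\|.\]
An algorithm is $C$-competitive if this is always at most $C$ times the cost of the best path chosen with knowledge of all requests.

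For arbitrary requests the order of the optimal ratio is known. Sellke \cite{Sel} gave a $d$-competitive algorithm for every norm, and Argue, Gupta, Guruganesh and Tang \cite{AGGT} independently obtained $O(d)$ in Euclidean space. Christianson \cite{Chr} recently proved an $\Omega(d)$ lower bound for every norm.

That lower bound does not apply to the \emph{nested} problem, where
\[K_1\supseteq K_2\supseteq\dots\supseteq K_T.\]
Here Bansal et al.\ \cite{BBEKU} obtained the first finite ratio, and Argue et al.\ \cite{ABCGL} reduced it to $O(d\log d)$. Bubeck, Klartag, Lee, Li and Sellke \cite{BKLLS} then proved the bound $O(\sqrt{dD\log d})$ whenever some $1$-strongly convex function takes values in $[0,D]$ on the unit ball. In Euclidean space this is $O(\sqrt{d\log d})$, against the lower bound $\sqrt d$ of \cite{FL}. To our knowledge the gap has not been narrowed since. For example, $O(\sqrt{d\log d})$ is the bound used in the recent application \cite{SC}. Mart\'inez-Rubio and Guzm\'an \cite{MG} determine the optimal movement for short sequences, $T\le d$, again up to logarithmic factors.

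\subsection{Notation and a Reduction}

We write $B$ for the closed unit ball of $\|\cdot\|$, and $\|\cdot\|_*$ for the dual norm. Lipschitz constants and strong convexity refer to $\|\cdot\|$. Thus an $\alpha$-strongly convex function $g$ satisfies
\[g\Big(\frac{x+y}2\Big)\le\frac{g(x)+g(y)}2-\frac\alpha8\|x-y\|^2.\]
A \emph{convex body} is a compact convex set with nonempty interior. Requests need not be bodies. The letter $C$ and the constants implicit in $O(\cdot)$, $\Omega(\cdot)$ and $\lesssim$ are universal.

As observed in \cite{ABCGL}, it is enough to bound the movement inside a fixed ball.

\begin{lem}[\cite{ABCGL}]\label{lem:reduction}
Suppose an online algorithm started at $0$ serves every nested sequence in $rB$ with total movement at most $M$. Then nested chasing has an $O(1+M/r)$-competitive algorithm.
\end{lem}

\begin{proof}
The offline cost at time $t$ is the distance $r_t$ from $x_0$ to $K_t$. Stay at $x_0$ while $r_t=0$. While $2^{k-1}<r_t\le2^k$, run a rescaled copy of the algorithm, restarted from $x_0$, on the sets $K_t\cap(x_0+2^kB)$. This phase costs $O(2^k(1+M/r))$, and these costs sum geometrically.
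\end{proof}

\subsection{Our Results}

We give a deterministic $O(\sqrt{dD})$-competitive algorithm under the hypothesis of \cite{BKLLS} (Theorem~\ref{thm:mirror}). This is optimal in $\ell^p_d$ when $p$ is bounded away from $1$. For $p$ near $1$ the parameter $D$ itself contributes a logarithm, and we remove that one as well (Theorem~\ref{thm:lp}). The resulting bounds compare as follows.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
norm & \cite{BKLLS} & this paper\\\hline
$\ell^2$ & $O(\sqrt{d\log d})$ & $\Theta(\sqrt d)$\\
$\ell^p$, $p\ge2$ & $O(d^{1-1/p}\sqrt{\log d})$ & $\Theta(d^{1-1/p})$\\
$\ell^p$, $1+1/\log d\le p\le 2$ & $O(\sqrt{d\log d/(p-1)})$ & $\Theta(\sqrt d)$\\
$\ell^p$, $1\le p<1+1/\log d$ & $O(\sqrt d\log d)$ & $\Theta(\sqrt d)$\\
general & $O(\sqrt{dD\log d})$ & $O(\sqrt{dD})$
\end{tabular}
\end{center}

The lower bounds are those of \cite{FL,BKLLS}, and the case $p\gtrsim\log d$ already follows from \cite{Sel}. It was conjectured in \cite{BKLLS} that their bound is nearly tight in a general normed space. Proposition~\ref{prop:example} gives norms for which even $\sqrt{dD}$ is too large by a factor $\Omega(d^{1/6})$. We make no claim about running time.

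Our starting point is the weighted centroid of \cite{BKLLS}, whose movement is charged to the logarithm of a weighted volume. That potential has range $d\log d$, because each of $\log d$ length scales contributes $d$. In Section~\ref{sec:gibbs} we give the fine scales geometrically decreasing weights, which brings the range down to $O(d)$. The associated measure need not be log-concave, but enough log-concavity survives to make a region around its centroid stable. Section~\ref{sec:movement} finds a short path through these regions. Sections~\ref{sec:mirror} and~\ref{sec:lp} choose the parameters.

\section{A Multiscale Gibbs Measure and Its Central Regions}\label{sec:gibbs}

To each integer $j$ we attach a temperature $m_j$ and a length $\eps_j$:
\[m_j=2^{-j},\qquad \eps_j=\begin{cases}m_j^{11}&j\ge0,\\ m_j^{6/7}&j\le0.\end{cases}\]
One should think of $\eps_j/m_j$ as the distance paid per unit of potential at level $j$. It decays geometrically in both directions. Negative levels are used only in Section~\ref{sec:lp}, so a reader interested in Euclidean space may take $L=0$ below.

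\begin{defn}
A \emph{ladder} on the ball $Q=RB$ consists of an integer $L\ge0$, a continuous convex function $\psi:Q\to[0,\infty)$, and convex functions $W_j:\R^d\to\R$ for $j\ge-L$ with $\int e^{-W_j}=1$. We require that for every $j\ge-L$ and all $o_{-L},\dots,o_{j-1}\in\R^d$,
\begin{equation}\label{eq:sc}
U_j(y):=\psi(y)+\sum_{k=-L}^{j-1}m_kW_k(o_k-y)\quad\text{is $\frac{m_j}{\eps_j^2}$-strongly convex on $Q$.}
\end{equation}
The \emph{cost} of the ladder is
\[\Gamma=\max_Q\psi+\sum_{j\ge-L}m_jS_j,\qquad\text{where}\quad S_j=\log\int_{\R^d}\max_{y\in Q}e^{-W_j(o-y)}\,do\ \ge0.\]
\end{defn}

Informally, $o_j$ is an observation of an unknown point $y$ with noise density $e^{-W_j}$, and \eqref{eq:sc} says that the observations before level $j$ locate $y$ to accuracy $\eps_j$ in each direction. The number $S_j$ is the logarithm of a Shtarkov integral, which for Gaussian noise is a Wills functional; see \cite{Mou}. All of our upper bounds come from the following statement, proved in Section~\ref{sec:movement}.

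\begin{thm}\label{thm:ladder}
If $RB$ carries a ladder of cost $\Gamma<\infty$, then nested convex body chasing has a deterministic $O(1+(1+\Gamma)/R)$-competitive algorithm.
\end{thm}

Fix such a ladder and a last level $J\ge1$. No constant below depends on $L$ or $J$. We put $o_J=y$ and $o_{<j}=(o_{-L},\dots,o_{j-1})$.

\begin{defn}
Let $K\subseteq Q$ be a convex body. Set $V^K_{J+1}=U_J(y)$ if $y\in K$, and $V^K_{J+1}=+\infty$ otherwise. For $j=J,\dots,-L$ define the \emph{free energy}
\begin{equation}\label{eq:rec}
V_j^K(o_{<j})=-m_j\log\int_{\R^d}\exp\big(-V^K_{j+1}(o_{<j},o_j)/m_j\big)\,do_j.
\end{equation}
A \emph{node} of level $i\in\{-L,\dots,J\}$ is a value of $o_{<i}$. The \emph{Gibbs measure} of $K$ at this node is the law of $(o_i,\dots,o_J)$ obtained by drawing each $o_j$ in turn from the density $\exp((V_j^K-V_{j+1}^K)/m_j)$.
\end{defn}

The only node of level $-L$ is called the \emph{root}. Recursions of the form \eqref{eq:rec} are familiar from spin glass theory and from the maximization of multiscale entropies \cite{AA,CCM}. We first bound the range of the free energy.

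\begin{lem}\label{lem:range}
At every node, $V_i^K$ is finite, is continuous in $K$ for the Hausdorff metric, and strictly increases when $K$ is replaced by a smaller convex body. At the root,
\[V^K_{-L}-V^Q_{-L}\le\Gamma+m_J\log\frac{\vol(Q)}{\vol(K)}.\]
\end{lem}

\begin{proof}
We claim that for $j\le J$,
\[\min_QU_j-\sum_{k=j}^{J-1}m_kS_k-m_J\log\vol(K)\ \le\ V_j^K\ \le\ -m_J\log\int_Ke^{-U_j(y)/m_J}dy.\]
For the lower bound, replace $U_j(y)$ and each $W_k(o_k-y)$ with $k\ge j$ by its minimum over $y\in Q$. The integrals in \eqref{eq:rec} then factor. The upper bound is an equality for $j=J$. If it holds for $j+1$, then Minkowski's integral inequality with $q=m_j/m_J\ge1$ gives
\[e^{-V_j^K/m_j}\ge\int\big\|e^{-U_{j+1}/m_j}\big\|_{L^q(K)}do_j\ge\Big\|\int e^{-U_{j+1}/m_j}do_j\Big\|_{L^q(K)}=\big\|e^{-U_j/m_j}\big\|_{L^q(K)},\]
which is the upper bound for $j$. The claim gives finiteness, and it gives the estimate at the root because $U_{-L}=\psi$. Strict monotonicity and continuity follow by downward induction in \eqref{eq:rec}. For continuity, use dominated convergence with the integrands for $Q$ as majorants.
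\end{proof}

The next lemma says that the Gibbs measure concentrates as a strongly log-concave measure would. It is proved in the appendix.

\begin{lem}\label{lem:conc}
Let $K'\subseteq K\subseteq Q$ be convex bodies with Gibbs measures $\nu$ and $\mu$, respectively, at a node of level $i$. Let $\Delta=V_i^{K'}-V_i^K$. For every $1$-Lipschitz function $F$ of $y$ and every $s\in\R$,
\[\log\E_\mu e^{s(F-\E_\mu F)}\le s^2\eps_i^2\qquad\text{and}\qquad|\E_\nu F-\E_\mu F|\le2\eps_i\sqrt{\Delta/m_i}.\]
\end{lem}

At level $0$ the centroid $\E_\mu y$ therefore moves by at most $2\sqrt\Delta$. This is enough for requests with $\Delta\gtrsim1$, but not for a long run of requests with tiny $\Delta$. We will let the player lag behind the centroid, inside the following variant of the zonoid trimmed regions of Koshevoy and Mosler \cite{KM}.

\begin{defn}
Let $\mu$ be the Gibbs measure of $K$ at a given node. For $0\le c\le1$, the \emph{central region} is
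\[Z_K(c)=\big\{\E_\mu[h(y)\,y]\ :\ \E_\mu h=1,\ |h-1|\le c\big\}.\]
\end{defn}

This is a compact convex subset of $K$ that grows with $c$, and $Z_K(0)$ consists of the centroid. Its support function is
\begin{equation}\label{eq:support}
\max_{z\in Z_K(c)}v^\top z=\E_\mu v^\top y+c\min_{a\in\R}\E_\mu|v^\top y-a|.
\end{equation}
Indeed, $\E_\mu[h\,v^\top y]=\E_\mu v^\top y+\E_\mu[(h-1)(v^\top y-a)]$ for every $a$, and we may take $h=1+c\,\mathrm{sign}(v^\top y-a)$ when $a$ is a median.

Our main geometric statement is that a small increase in free energy can be absorbed almost entirely by a small increase in $c$. Its proof is also in the appendix.

\begin{thm}\label{thm:stable}
There is a universal $\kappa\in(0,\frac12)$ such that the following holds with
\[\tau_j=\kappa\eps_j,\qquad\eta_j=2^{-j-2}\qquad(j\ge0).\]
Fix a node of level $i\le0$ and an integer $j\ge|i|$. If $K'\subseteq K\subseteq Q$ are convex bodies with $V_i^{K'}-V_i^K\le\tau_j$, then for $0\le c\le1-\eta_j$,
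\[Z_K(c)\subseteq Z_{K'}(c+\eta_j)+\eta_j\eps_jB.\]
\end{thm}

We will use two features of this bound: the increments $\eta_j$ are summable, and so are the errors per unit of free energy, $\eta_j\eps_j/\tau_j$.

\section{Movement Proportional to the Free Energy}\label{sec:movement}

It is convenient to work in continuous time. Let $(P_t)_{t\ge0}$ be a decreasing, Hausdorff continuous family of convex bodies in $Q$. A path $(z_t)$ is \emph{online} if $z_t$ depends on this family only through $(P_s)_{s\le t}$. Once a node of level $i$ is fixed, we abbreviate
\[\Phi_t=V_i^{P_t},\qquad Z_t(c)=Z_{P_t}(c).\]
We also put $c_i=1-2^{i-1}$ for $i\le1$, so that $c_1=0$. All paths below are built from integrals, first hitting times, limits, and nearest points with ties broken by least Euclidean norm. They are therefore Borel functions of the time and the node.

The following lemma turns a path that is slow on one time scale into a path that is slow on all time scales. It averages over shorter and shorter windows of the past, and returns to a slightly larger central region after each average.

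\begin{lem}\label{lem:smooth}
Fix a node of level $i=-n\le0$. Let $p_t\in Z_t(c_{i+1})$ be an online path such that $\|p_t-p_s\|\le A\tau_n$ whenever $s\le t$ and $\Phi_t-\Phi_s\le\tau_n$. Then there is an online path $z_t\in Z_t(c_i)$ with
\[\|z_t-z_s\|\le(A+C2^{-n})(\Phi_t-\Phi_s)\qquad\text{for all }s\le t.\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:range}, $\Phi_t$ is continuous and nondecreasing, and $P_t$ is constant on any interval where $\Phi_t$ is. So we may use $u=\Phi_t$ as the time. Write $p(u)$ and $Z(u,c)$ for $p_t$ and $Z_t(c)$ at the first time $t\ge0$ with $\Phi_t\ge u$. In particular, both are constant for $u\le\Phi_0$.

For $j\ge n$ let $\gamma_j=c_{i+1}+\sum_{k=n}^{j-1}\eta_k$. These numbers increase to $c_{i+1}+2^{-n-1}=c_i$. Starting from $p^n=p$, define
\[w^j(u)=\frac1{\tau_j}\int_{u-\tau_j}^up^j(r)\,dr,\qquad p^{j+1}(u)=\text{a point of $Z(u,\gamma_{j+1})$ nearest to $w^j(u)$}.\]
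These paths are online, and $p^j(r)\in Z(r,\gamma_j)$. By Theorem~\ref{thm:stable}, every point in the average defining $w^j(u)$ lies in the convex set $Z(u,\gamma_{j+1})+\eta_j\eps_jB$. Hence
\begin{equation}\label{eq:proj}
\|p^{j+1}(u)-w^j(u)\|\le\eta_j\eps_j.
\end{equation}

Let $A_j$ be the Lipschitz constant of $w^j$. Its derivative is $(p^j(u)-p^j(u-\tau_j))/\tau_j$ almost everywhere. So $A_n\le A$ by hypothesis, and \eqref{eq:proj} gives
\[A_{j+1}\le A_j+\frac{2\eta_j\eps_j}{\tau_{j+1}}=A_j+\frac{2^{12}}{\kappa}\eta_j.\]
Thus $A_j\le A+C2^{-n}$ for all $j$. Also $\|w^{j+1}(u)-w^j(u)\|\le\eta_j\eps_j+A_j\tau_{j+1}$, which is summable. Therefore $w^j$ converges uniformly to an online $(A+C2^{-n})$-Lipschitz path $w$. By \eqref{eq:proj}, $w(u)$ lies in the closed set $Z(u,c_i)$. Take $z_t=w(\Phi_t)$.
\end{proof}

When $L=0$, one application of this lemma to the centroid gives the path we want. When $L>0$ we start at level $0$ and work back to the root, averaging and smoothing once per level.

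\begin{thm}\label{thm:path}
At the root there is an online path $z_t\in Z_t(c_{-L})$ with $\|z_t-z_s\|\le C(\Phi_t-\Phi_s)$ for all $s\le t$.
\end{thm}

\begin{proof}
We show by induction on $n=0,\dots,L$ that every node of level $i=-n$ has an online path $z_t\in Z_t(c_i)$ with $\|z_t-z_s\|\le\Lambda_n(\Phi_t-\Phi_s)$, where the $\Lambda_n$ are bounded by a universal constant.

For $n=0$, let $p_t\in Z_t(0)$ be the centroid. By Lemma~\ref{lem:conc} it satisfies the hypothesis of Lemma~\ref{lem:smooth} with $A=2/\sqrt\kappa$. So $\Lambda_0=O(1)$.

Now fix a node of level $i=-n<0$. Each value $o$ of $o_i$ gives a node of level $i+1$, with free energy $\Phi_t(o)$ and a path $z_t(o)$ supplied by induction. Let $\mu_t$ be the Gibbs measure of $P_t$ at our node, let $\pi_t$ be the law of $o_i$ under $\mu_t$, and put
\[p_t=\E_{o\sim\pi_t}z_t(o).\]
The right side of \eqref{eq:support} is concave in the measure, so $p_t\in Z_t(c_{i+1})$.

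Take $s\le t$ with $\Delta:=\Phi_t-\Phi_s\le\tau_n$, and let $\Delta(o)=\Phi_t(o)-\Phi_s(o)\ge0$. Then
\[\frac{d\pi_t}{d\pi_s}(o)=e^{(\Delta-\Delta(o))/m_i},\qquad p_t-p_s=\E_{\pi_t}[z_t(o)-z_s(o)]+\int z_s(o)\,d(\pi_t-\pi_s).\]
We bound the two terms separately.

\textbf{Movement of the paths.} Since $\E_{\pi_t}e^{(\Delta(o)-\Delta)/m_i}=1$, Jensen's inequality gives $\E_{\pi_t}\Delta(o)\le\Delta$. So the first term has norm at most $\Lambda_{n-1}\tau_n$.

\textbf{Movement of the weights.} Let $\xi=\tau_n/m_i=\kappa2^{-12n}$ and $\rho=d\pi_t/d\pi_s-1$. Then $-1\le\rho\le2\xi\le1$ and $\E_{\pi_s}\rho=0$, so $\E_{\pi_s}|\rho|\le4\xi$. Given $\|v\|_*=1$, put $f(y)=v^\top(y-\E_{\mu_s}y)$ and $G(o)=f(z_s(o))$. The inner product of $v$ with the second term is $\E_{\pi_s}[\rho G]$. Because $z_s(o)$ lies in a central region, $|G(o)|\le2\,\E_{\mu_s}[\,|f|\mid o_i=o]$. By Lemma~\ref{lem:conc}, $\mu_s(|f|\ge r)\le2e^{-r^2/(4\eps_i^2)}$ for $r\ge0$. Hence for every $\lambda\ge0$,
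\[|\E_{\pi_s}[\rho G]|\le\lambda\,\E_{\pi_s}|\rho|+\E_{\pi_s}(|G|-\lambda)_+\le4\lambda\xi+\E_{\mu_s}(2|f|-\lambda)_+\le4\lambda\xi+C\eps_ie^{-\lambda^2/(16\eps_i^2)}.\]
Take $\lambda=4\eps_i\sqrt{\log(1/\xi)}$ and recall that $\eps_i/m_i=2^{-n/7}$. The second term then has norm at most $C\sqrt n\,2^{-n/7}\tau_n$.

Lemma~\ref{lem:smooth} now gives the required path with $\Lambda_n\le\Lambda_{n-1}+C\sqrt n\,2^{-n/7}$. These increments are summable.
\end{proof}

It remains to serve actual requests, whose volume may be tiny or zero. We pad them by a small ball and correct the resulting error with the Steiner point, as in \cite{BKLLS}. The padding can be as small as we like, because the volume enters Lemma~\ref{lem:range} only with the weight $m_J$.

\begin{lem}[{\cite[Theorem 2.1]{BKLLS}}]\label{lem:steiner}
The Steiner point of a nonempty compact convex set belongs to the set. Along a nested sequence of such sets in a Euclidean ball of radius $r$ in $\R^d$, it moves a total Euclidean distance of at most $dr$.
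\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:ladder}]
By Lemma~\ref{lem:reduction}, it suffices to serve nested requests $K_n\subseteq\frac R2B$ with movement $O(R+1+\Gamma)$. Choose an integer $N\ge L$ with $2^N\ge d^{3/2}$. Put $r=\eta_N\eps_N$ and $\delta=\min(r,R/2)$, and choose $J\ge1$ with $m_Jd\log(R/\delta)\le1$.

Let $P_0=Q$ and $P_n=K_n+\delta B$ for $n\ge1$. Interpolate by $P_{n-1+\theta}=(1-\theta)P_{n-1}+\theta P_n$ for $\theta\in[0,1]$. This family is decreasing and continuous, and it is known up to time $n$ once $K_n$ is revealed. Let $z_t$ be the path of Theorem~\ref{thm:path}. By Lemma~\ref{lem:range}, the free energy $\Phi_t$ of the root increases by at most $\Gamma+1$ in total. So the path has length $O(1+\Gamma)$.

Divide the rounds greedily into epochs: an epoch that starts in round $s$ contains the rounds $n\ge s$ with $\Phi_n-\Phi_s\le\tau_N$. There are at most $1+(1+\Gamma)/\tau_N$ epochs. Since $c_{-L}+\eta_N\le1$, Theorem~\ref{thm:stable} shows that throughout the epoch
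\[z_s\in P_n+rB\subseteq K_n+2rB.\]
By John's theorem there is a Euclidean norm with $\|x\|\le|x|\le\sqrt d\,\|x\|$. In round $n$ the algorithm plays the Steiner point, for this norm, of the nonempty set $K_n\cap(z_s+2rB)$.

By Lemma~\ref{lem:steiner}, the movement within an epoch is at most $2rd^{3/2}$. Leaving $z_s$ and returning to it adds at most $4r$. The total movement is therefore at most
\[\|z_1\|+O(1+\Gamma)+6rd^{3/2}\Big(1+\frac{1+\Gamma}{\tau_N}\Big).\]
This is $O(R+1+\Gamma)$, because $rd^{3/2}\le\eps_N=\tau_N/\kappa$ and $\eps_N\le1$.
\end{proof}

\section{Competitive Ratio $\sqrt{dD}$ with a Mirror Map}\label{sec:mirror}

A strongly convex function gives a ladder with no negative levels. We use rescaled copies of the same function at every level.

\begin{thm}\label{thm:mirror}
Suppose $\phi:\R^d\to\R$ is $1$-strongly convex for $\|\cdot\|$ and $0\le\phi\le D$ on $B$. Then nested convex body chasing in $(\R^d,\|\cdot\|)$ has a deterministic $O(\sqrt{dD})$-competitive algorithm.
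\end{thm}

\begin{proof}
Replacing $\phi(x)$ by $\frac12(\phi(x)+\phi(-x))-\phi(0)$, we may assume that $\phi(0)=0$ and $\phi(x)\ge\frac12\|x\|^2$. In particular $D\ge\frac12$. Let $R=\sqrt{d/D}$ and $\psi(y)=R^2\phi(y/R)$. Then $\psi$ is $1$-strongly convex on $\R^d$, and $0\le\psi\le d$ on $Q=RB$. Take $L=0$ and
\[W_j(x)=\psi(x/\eps_{j+1})+\log\Big(\eps_{j+1}^d\int_{\R^d} e^{-\psi}\Big).\]
Condition \eqref{eq:sc} holds for $j=0$ because of $\psi$. It holds for $j\ge1$ because $m_{j-1}W_{j-1}$ is $m_{j-1}/\eps_j^2$-strongly convex. For $y\in Q$ and $0<\eps\le1$, convexity gives
\[\psi\Big(\frac{o-y}\eps\Big)\ge\psi(o-y)\ge2\psi(o/2)-\psi(y)\ge\psi(o/2)-d.\]
Hence $S_j\le d+d\log(2/\eps_{j+1})\lesssim d(j+1)$, and
\[\Gamma\lesssim d+d\sum_{j\ge0}2^{-j}(j+1)\lesssim d.\]
Theorem~\ref{thm:ladder} gives the ratio $O(1+d/R)=O(\sqrt{dD})$.
\end{proof}

We use the same mirror maps as \cite{BKLLS}. For $p\ge2$, the function $\frac12\|x\|_2^2$ is $1$-strongly convex for $\ell^p$ and has $D=\frac12d^{1-2/p}$. For $\frac32\le p\le2$, the function $\frac1{2(p-1)}\|x\|_p^2$ is $1$-strongly convex for $\ell^p$ and has $D\le1$.

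\begin{cor}\label{cor:lp}
For $\frac32\le p\le\infty$, nested chasing in $\ell^p_d$ has competitive ratio $O(\max(\sqrt d,d^{1-1/p}))$. In particular, the Euclidean ratio is $O(\sqrt d)$.
\end{cor}

\section{Optimal Competitive Ratio for Every $\ell^p$ Norm}\label{sec:lp}

In $\ell^1_d$ the best $D$ has order $\log d$, so Theorem~\ref{thm:mirror} gives only $O(\sqrt{d\log d})$. To do better we use a function $\psi$ of smaller range, which has too little curvature in the large coordinates. A point of the ball has few large coordinates, so observations at the negative levels can supply the missing curvature cheaply. Large and small coordinates are also treated separately, in a different way, in \cite{MG}.

We first estimate $S_j$ for Gaussian noise.

\begin{lem}\label{lem:gauss}
Let $g_\sigma$ be the density of $N(0,\sigma^2I_n)$, and let $S=\log\int_{\R^n}\max_{\|y\|_1\le n}g_\sigma(o-y)\,do$. Then $S\le n(1+\log(1+1/\sigma))$ for all $\sigma>0$, and $S\le3n\sqrt{\log\sigma}/\sigma$ for $\sigma\ge2$.
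\end{lem}

\begin{proof}
For $\beta>0$, multiply $g_\sigma(o-y)$ by $e^{\beta(n-\|y\|_1)/\sigma}\ge1$ and maximize over all $y\in\R^n$. The resulting integral factors over the coordinates. The minimum over $s$ of $\frac12(t-s)^2+\beta|s|$ is $t^2/2$ for $|t|\le\beta$, and is $\beta|t|-\beta^2/2$ otherwise. Integrating in $t$ gives
\[S/n\le\beta/\sigma+\log\big(1+e^{-\beta^2/2}/\beta\big).\]
Take $\beta=\sigma$ for the first bound and $\beta=\sqrt{2\log\sigma}\ge1$ for the second.
\end{proof}

For the rest of the section, let $\sigma_j=\eps_{j+1}$ for $j\ge0$ and $\sigma_j=m_j^{8/7}$ for $j<0$. If $S_j$ denotes the quantity in Lemma~\ref{lem:gauss} for $\sigma=\sigma_j$, then
\begin{equation}\label{eq:gausscost}
\sum_{j\in\mathbb Z}m_jS_j\lesssim n\sum_{j\ge0}2^{-j}(j+1)+n\sum_{j<0}\sqrt{|j|}\,2^{-|j|/7}\lesssim n.
\end{equation}

\begin{thm}\label{thm:lp}
For all $d\ge1$ and $1\le p\le\infty$, the optimal competitive ratio for nested convex body chasing in $\ell^p_d$ is $\Theta(\max(\sqrt d,d^{1-1/p}))$, with universal constants.
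\end{thm}

\begin{proof}
The lower bound $\Omega(\max(\sqrt d,d^{1-1/p}))$ is proved in \cite[Section 5]{BKLLS}, extending \cite{FL}. By Corollary~\ref{cor:lp}, it remains to prove the upper bound $O(\sqrt d)$ for $1\le p\le\frac32$.

Rescaling the norm does not change competitive ratios, so let $\|y\|=\frac12d^{1/2-1/p}\|y\|_p\le\|y\|_2$ and $R=\frac12\sqrt d$. Then
\[Q=\Big\{y:\sum_k|y_k|^p\le d\Big\}\subseteq\{y:\|y\|_1\le d\}.\]
Choose $L\ge0$ with $\sigma_{-L-1}\ge1+d$. Let $W_j=-\log g_{\sigma_j}$ and $\psi(y)=\sum_k\chi(y_k)$, where
\[\chi(0)=\chi'(0)=0,\qquad\chi''(s)=(1+|s|)^{-9/8}.\]
Since $|\chi'|\le8$, we have $0\le\psi\le8d$ on $Q$. Together with \eqref{eq:gausscost}, this gives $\Gamma\lesssim d$. Theorem~\ref{thm:ladder} then gives the ratio $O(\sqrt d)$, once we check \eqref{eq:sc}.

For $j\ge1$, the Hessian of $m_{j-1}W_{j-1}$ is $m_{j-1}\eps_j^{-2}I$, which is enough. Let $-L\le j\le0$ and put $\sigma=\sigma_{j-1}=(2m_j)^{8/7}$. The Hessian of $U_j$ at $y\in Q$ is diagonal, with entries
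\[H_k\ge\min(\sigma,1+|y_k|)^{-9/8}.\]
For $j>-L$ this holds because $m_{j-1}W_{j-1}$ has Hessian $\sigma^{-9/8}I$. For $j=-L$ it holds because $1+|y_k|\le\sigma$. Let $r=p/(2-p)\ge p$. Then $H_k^{-r}\le\sigma^{9r/8-p}(1+|y_k|)^p$, and the average of $(1+|y_k|)^p$ over $k$ is at most $2^p$. So
\[\Big(\frac1d\sum_kH_k^{-r}\Big)^{1/r}\le2^{2-p}\sigma^{p-7/8}\le2\sigma^{5/8}\le4m_j^{5/7}=\frac{4\eps_j^2}{m_j}.\]
By H\"older's inequality, every $u\in\R^d$ satisfies
\[\|u\|^2=\frac14d^{-1/r}\|u\|_p^2\le\frac14\Big(\frac1d\sum_kH_k^{-r}\Big)^{1/r}\sum_kH_ku_k^2\le\frac{\eps_j^2}{m_j}\sum_kH_ku_k^2.\]
This proves \eqref{eq:sc}.
\end{proof}

For other norms, negative levels can save a power of $d$. So $D$ and $d$ do not give the right order through the formula $\sqrt{dD}$, even up to logarithms.

\begin{prop}\label{prop:example}
Let $n=k^3$ and $d=k+n$, and give $\R^k\times\R^n$ the norm $\|(a,b)\|=\max(\|a\|_\infty,\|b\|_2)$. Nested chasing in this space has competitive ratio $O(\sqrt d)$, while every $\phi$ as in Theorem~\ref{thm:mirror} has $\sqrt{dD}\gtrsim d^{2/3}$.
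\end{prop}

\begin{proof}
If $\|e\|=1$, strong convexity gives $\max(\phi(x+e),\phi(x-e))\ge\phi(x)+\frac12$. Starting at $0$ and applying this to the first $k$ coordinate vectors in turn, we get $D\ge k/2$.

For the upper bound let $R=\sqrt n$, and let $L\ge0$ be the least integer with $\eps_{-L}\ge\sqrt n$. Then $m_{-L}\le2n^{7/12}$. Put
\[\psi(a,b)=\frac{m_{-L}}{2\eps_{-L}^2}\|a\|_2^2+\frac12\|b\|_2^2,\qquad e^{-W_j(a,b)}=g_{\eps_{j+1}}(a)\,g_{\sigma_j}(b).\]
The Hessian of $U_j$ is at least $m_j\eps_j^{-2}I$. On the first block this comes from $\psi$ if $j=-L$, and from $W_{j-1}$ otherwise. On the second block it comes from $\psi$ if $j\le0$, and from $W_{j-1}$ otherwise. Since $\|\cdot\|\le\|\cdot\|_2$, condition \eqref{eq:sc} holds.

On $Q$ we have $\psi\le km_{-L}+n$. Each $S_j$ is a sum over the two blocks. The second block contributes $O(n)$ to $\Gamma$ by \eqref{eq:gausscost}. By Lemma~\ref{lem:gauss}, rescaled by $\sqrt n$, the first contributes at most
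\[\sum_{j\ge-L}m_jk\big(1+\log(1+\sqrt n/\eps_{j+1})\big)\lesssim km_{-L}\log(2n)\lesssim n^{11/12}\log(2n).\]
So $\Gamma\lesssim n$, and Theorem~\ref{thm:ladder} gives the ratio $O(\sqrt n)$.
\end{proof}

\appendix

\section{Analysis of the Multiscale Gibbs Measure}

Throughout the appendix we fix a node of level $i$ and a convex body $K\subseteq Q$ with Gibbs measure $\mu$ at that node. When a convex body $K'\subseteq K$ is given, $\nu$ is its Gibbs measure and $\Delta=V_i^{K'}-V_i^K$.

\subsection{Basic facts about the free energy}

We use one tool from convex geometry.

\begin{thm}[Pr\'ekopa--Leindler \cite{Pre}]\label{thm:PL}
Let $\lambda\in(0,1)$, and let $f,g,h\ge0$ be measurable on $\R^d$ with $h((1-\lambda)x+\lambda x')\ge f(x)^{1-\lambda}g(x')^\lambda$ for all $x,x'$. Then $\int h\ge(\int f)^{1-\lambda}(\int g)^\lambda$.
\end{thm}

It implies that each step of \eqref{eq:rec}, whatever its temperature, preserves an inequality of the form
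\begin{equation}\label{eq:PL}
V((1-\lambda)\omega+\lambda\omega')\le(1-\lambda)V'(\omega)+\lambda V''(\omega')+\text{const}\qquad\text{for all }\omega,\omega',
\end{equation}
with the same constant. Here $\omega$ and $\omega'$ range over the variables $o_i,o_{i+1},\dots$ that have not yet been integrated out.

For a Borel function $g:Q\to(-\infty,\infty]$ that is bounded below, let $V_j^{K,g}$ be the result of \eqref{eq:rec} started from $V^K_{J+1}+g(y)$.

\begin{lem}\label{lem:jensen}
We have $V_i^{K,g}-V_i^K\le-m_i\log\E_\mu e^{-g/m_i}\le\E_\mu g$.
\end{lem}

\begin{proof}
Let $g_j=V_j^{K,g}-V_j^K$ for $j\le J$, and $g_{J+1}=g$. By \eqref{eq:rec}, $e^{-g_j/m_j}=\E_\mu[e^{-g_{j+1}/m_j}\mid o_{<j}]$. For $j\ge i$ the map $x\mapsto x^{m_j/m_i}$ is concave, so $e^{-g_j/m_i}\ge\E_\mu[e^{-g_{j+1}/m_i}\mid o_{<j}]$. Iterating gives the first inequality. The second is Jensen's inequality.
\end{proof}

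For $j\ge i$, let $\mu_{<j}$ and $\nu_{<j}$ be the laws of $o_{<j}$, and let $\Delta_j=V_j^{K'}-V_j^K\ge0$, which is a function of $o_{<j}$. For $j>J$ we take $o_{<j}$ to consist of all the variables, including $y$, and we set $\Delta_j=0$.

\begin{lem}\label{lem:KL}
For every $j\ge i$, we have $m_j\KL(\nu_{<j}\,\|\,\mu_{<j})+\E_\nu\Delta_j\le\Delta$.
\end{lem}

\begin{proof}
For $i\le k\le J$, the logarithm of the ratio of the conditional densities of $o_k$ under $\nu$ and $\mu$ is $(\Delta_k-\Delta_{k+1})/m_k$, $\nu$-almost surely. So the conditional relative entropy $\KL_k\ge0$ satisfies $m_k\KL_k=\Delta_k-\E_\nu[\Delta_{k+1}\mid o_{<k}]$. Take expectations and sum over $i\le k\le\min(j-1,J)$. The claim follows from $m_k\ge m_j$ and the chain rule for relative entropy.
\end{proof}

\subsection{Concentration and the proof of Lemma~\ref{lem:conc}}

At a single temperature, the following argument is that of Maurey \cite{Mau} and Bobkov and Ledoux \cite{BL}.

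\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Let $\alpha=m_i/\eps_i^2$ and $\theta\in\R$. The function $V^K_{J+1}$ is the sum of $U_i(y)$ and a jointly convex function of $\omega=(o_i,\dots,o_J)$. By \eqref{eq:sc},
\[V^K_{J+1}\Big(\frac{\omega+\omega'}2\Big)\le\frac12V_{J+1}^{K,\theta F}(\omega)+\frac12V_{J+1}^{K,-\theta F}(\omega')+\frac{|\theta|}2\|y-y'\|-\frac\alpha8\|y-y'\|^2.\]
The last two terms add up to at most $\theta^2/(2\alpha)$. So we have an inequality of the form \eqref{eq:PL}, and integrating out all the variables gives
\[2V_i^K\le V_i^{K,\theta F}+V_i^{K,-\theta F}+\theta^2/\alpha.\]
Lemma~\ref{lem:jensen} gives $V_i^{K,-\theta F}\le V_i^K-\theta\,\E_\mu F$. Therefore
\begin{equation}\label{eq:tau}
\theta\,\E_\mu F-\theta^2/\alpha\le V_i^{K,\theta F}-V_i^K.
\end{equation}
By Lemma~\ref{lem:jensen}, the right side is at most $-m_i\log\E_\mu e^{-\theta F/m_i}$. Taking $\theta=-sm_i$ proves the first claim.

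By monotonicity and Lemma~\ref{lem:jensen} for $K'$, the right side of \eqref{eq:tau} is also at most $V_i^{K',\theta F}-V_i^K\le\Delta+\theta\,\E_\nu F$. So $\theta(\E_\mu F-\E_\nu F)\le\Delta+\theta^2/\alpha$ for every $\theta$. Optimizing over $\theta$ proves the second claim.
\end{proof}

When $F$ varies much less than $\eps_i$, a better estimate comes from splitting the variables at a finer level $j$.

\begin{lem}\label{lem:compare}
Let $j\ge i$ and $\Delta\le m_j$. If $F$ is a $1$-Lipschitz function of $y$ with $\E_\mu e^{|F|/b}\le3$ for some $b>0$, then
\[|\E_\nu F-\E_\mu F|\lesssim(b+\eps_j)\sqrt{\Delta/m_j}.\]
\end{lem}

\begin{proof}
We may assume $\Delta>0$. Let $G=\E_\mu[F\mid o_{<j}]$. If $j>J$, then $G=F$. If $j\le J$, then conditioning on $o_{<j}$ turns $\mu$ and $\nu$ into the Gibbs measures at that node of level $j$. In either case, Lemmas~\ref{lem:conc} and~\ref{lem:KL} give
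\[|\E_\nu F-\E_\nu G|\le2\eps_j\E_\nu\sqrt{\Delta_j/m_j}\le2\eps_j\sqrt{\Delta/m_j}.\]

By Jensen's inequality, $\E_\mu e^{|G|/b}\le3$. Using $e^x\le1+x+\frac12x^2e^{|x|}$, and $u^2\le8e^{u/2}$ for $u\ge0$, we get $\log\E_\mu e^{sG}\le s\,\E_\mu G+12s^2b^2$ whenever $|s|\le1/(2b)$. Since $G$ depends only on $o_{<j}$, the variational formula for relative entropy and Lemma~\ref{lem:KL} give
\[s(\E_\nu G-\E_\mu G)\le\Delta/m_j+12s^2b^2.\]
Take $s=\pm\sqrt{\Delta/m_j}/(2b)$, and note that $\E_\mu G=\E_\mu F$.
\end{proof}

\subsection{A substitute for Borell's lemma}

Under a log-concave measure, an affine function has exponential tails on the scale of its first absolute moment \cite{Bor}. The same is true for $\mu$ down to the length $\eps_j$, with a loss that is only polynomial in the ratio of temperatures.

\begin{lem}\label{lem:borell}
Let $j\ge i$ and $q=m_i/m_j$. If $f$ is an affine $1$-Lipschitz function of $y$, then $\E_\mu e^{|f|/b}\le3$ for $b=Cq^2(\E_\mu|f|+\eps_j)$.
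\end{lem}

\begin{proof}
Consider the free energy of a cut,
\[I(s)=V_i^{K\cap\{f\ge s\}}-V_i^K,\]
with $I(s)=\infty$ if $K\cap\{f\ge s\}$ has volume zero. The function $V_{J+1}^{K\cap\{f\ge s\}}$ is jointly convex in $s$ and $(o_i,\dots,o_J)$. Since \eqref{eq:PL} is preserved, $I$ is convex. Lemma~\ref{lem:jensen}, with $g=0$ on $\{f\ge s\}$ and $g=\infty$ elsewhere, gives
\begin{equation}\label{eq:tail}
\mu(f\ge s)\le e^{-I(s)/m_i}.
\end{equation}
Let $r=C_1q(\E_\mu|f|+\eps_j)$, where $C_1\ge2$ is chosen below. We show that $I$ rises by $\Omega(m_j)$ between $-r$ and $r$.

\textbf{Lower bound at $r$.} Suppose $I(r)\le m_j$. Apply Lemma~\ref{lem:compare} with $K'=K\cap\{f\ge r\}$, $F=\min(|f|,r)$ and $b=r$. Here $\E_\nu F=r$, $\E_\mu F\le r/2$ and $\eps_j\le r$, so $r/2\lesssim r\sqrt{I(r)/m_j}$. In all cases, then, $I(r)\ge a_0m_j$ for a universal $a_0\in(0,1]$ that does not depend on $C_1$.

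\textbf{Upper bound at $-r$.} By Markov's inequality, $\mu(f<-r)\le1/(C_1q)\le\frac12$. So \eqref{eq:tail} gives $I(-r)\le2m_i/(C_1q)=2m_j/C_1$. Choose $C_1=4/a_0$, so that $I(-r)\le a_0m_j/2$.

By convexity, for $s\ge r$,
\[I(s)\ge a_0m_j+(s-r)\frac{a_0m_j}{4r}\ge\frac{a_0m_js}{4r}.\]
Let $b=16qr/a_0$. Then \eqref{eq:tail} gives $\mu(f\ge s)\le e^{-4s/b}$ for $s\ge r$, and the same holds for $-f$. Integrating the tails,
\[\E_\mu e^{|f|/b}\le e^{r/b}+\frac2b\int_0^\infty e^{-3s/b}ds\le3.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}

\begin{proof}
Fix $v$ with $\|v\|_*=1$. Let $a$ be a median of $v^\top y$ under $\nu$, and put $f(y)=v^\top y-a$. Since $j\ge|i|$, we have $q=m_i/m_j\le4^j$. Also $\Delta/m_j\le\tau_j/m_j=\kappa2^{-10j}\le1$. Apply Lemma~\ref{lem:compare} to $f$ and to $|f|$, with the value of $b$ from Lemma~\ref{lem:borell}. This gives
\[\max\big(|\E_\mu f-\E_\nu f|,\ \big|\E_\mu|f|-\E_\nu|f|\big|\big)\le\beta\,(\E_\mu|f|+\eps_j),\qquad\beta=C\,2^{4j}\sqrt{\kappa2^{-10j}}=C\sqrt\kappa\,2^{-j}.\]
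The constant $C$ here does not depend on $\kappa$. Choose $\kappa\in(0,\frac12)$ small enough that $\beta\le\eta_j/4$ for all $j\ge0$.

Since $\beta\le\frac12$, the bound for $|f|$ implies $\E_\mu|f|+\eps_j\le2(\E_\nu|f|+\eps_j)$. So both differences are at most $\frac12\eta_j(\E_\nu|f|+\eps_j)$. Using \eqref{eq:support} for $K$ and then for $K'$,
\begin{align*}
\max_{z\in Z_K(c)}v^\top z&\le a+\E_\mu f+c\,\E_\mu|f|\\
&\le a+\E_\nu f+(c+\eta_j)\E_\nu|f|+\eta_j\eps_j\\
&=\max_{z\in Z_{K'}(c+\eta_j)}v^\top z+\eta_j\eps_j.
\end{align*}
This holds for every $v$ with $\|v\|_*=1$, which is the claimed inclusion.
\end{proof}

\end{document}
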